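\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hd}{\dim_{\mathrm H}}
\newcommand{\pd}{\dim_{\mathrm P}}
\newcommand{\dd}{\dim_{\mathrm{dyn}}}
\newcommand{\ub}{\overline{\dim}_{\mathrm B}}
\newcommand{\lb}{\underline{\dim}_{\mathrm B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\title{The Hausdorff and packing dimensions of self-affine sets are comparable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the packing dimension of every self-affine set in $\R^d$ is at most $C_d$ times its Hausdorff dimension, where $C_d$ depends only on $d$. The defining maps are arbitrary invertible affine contractions, and they may overlap in any way. It is known that the dynamical, Hausdorff, lower box and upper box dimensions of a self-affine set need not agree, and it was recently asked which values the last three can take together. Our theorem shows that all four are comparable, which gives a restriction in every ambient dimension. When the linear parts are completely reducible we find the optimal constant, which is $d$, and determine the closure of the set of attainable pairs of Hausdorff and packing dimensions. The proof combines a covering argument along invariant subspaces with entropy estimates for random concatenations of long words.
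\end{abstract}

\section{Hausdorff, box and packing dimensions}

Box dimensions measure a set using covers at a single scale, while the Hausdorff dimension allows many scales at once. For a general compact set, the Hausdorff dimension gives no upper bound on the box dimensions. Invariance can change this: Falconer \cite{Fal89} proved that these dimensions agree for every self-similar set, however its pieces overlap. We study how much of this survives when the similarities are replaced by affine maps.

For a non-empty bounded subset $E$ of a finite dimensional normed space, let $N(E,r)$ be the least number of sets of diameter at most $r$ which cover $E$. The lower and upper box dimensions are
\[
\lb E=\liminf_{r\to0}\frac{\log N(E,r)}{\log (1/r)},\qquad
\ub E=\limsup_{r\to0}\frac{\log N(E,r)}{\log (1/r)}.
\]
We write $\hd$ and $\pd$ for Hausdorff and packing dimension, and refer to \cite{FalBook} for background.

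A measure $\mu$ is \emph{exact dimensional} if $\log\mu(B(x,r))/\log r$ converges almost everywhere to a constant, denoted $\dim\mu$. For a bounded random vector $X$, let $H(X;r)$ be the Shannon entropy of the cube containing $X$ in a grid of side $r$. If the law $\mu$ of $X$ is exact dimensional, then by \cite{Young}
\begin{equation}\label{young}
\lim_{r\to0}\frac{H(X;r)}{\log(1/r)}=\dim\mu.
\end{equation}

\section{Self-affine sets: equal and distinct dimensions}

The Hausdorff and box dimensions of a self-affine set often agree. This holds for almost all translations when the norms are small enough \cite{Fal88}, and in the plane under irreducibility and separation assumptions \cite{BHR, HR}. See \cite{LPZ, Rap} for recent dimension formulae in higher dimensions. In general, equality fails in three ways. Bedford and McMullen \cite{Bedford, McMullen} showed that the Hausdorff dimension can be smaller than the box dimension. Das and Simmons \cite{DS} showed that it can exceed the supremum of the dimensions of invariant measures. Very recently, an overlapping self-affine set in $\R^3$ with distinct lower and upper box dimensions was constructed in \cite{Box}.

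Open Problem 1.6 of \cite{Box} asks, for fixed $d\geq2$, which triples $(\hd F,\lb F,\ub F)$ are attained by self-affine sets $F\subset\R^d$. A basic part of this problem is whether self-affinity imposes any quantitative relation besides the order of the three numbers. For example, can the Hausdorff dimension tend to $0$ while the box dimension stays bounded below? A self-affine set which is not a point has positive Hausdorff dimension \cite{XYS}, but the bound depends on the maps. A direct application of the method of \cite{Fal89} gives a bound which degenerates as the maps become more eccentric. We know of no earlier estimate which is uniform over all self-affine sets in $\R^d$.

Our setting is as follows. Let $\Phi=\{f_i(x)=A_ix+t_i\}$ be a finite family of invertible affine contractions of $\R^d$. Its \emph{self-affine set} is the non-empty compact set $F=\bigcup_i f_i(F)$. For a word $w=i_1\cdots i_n$ of length $|w|=n$, put $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$, and let $A_w$ be its linear part. Feng \cite{Feng} proved that the image of any ergodic shift invariant measure under the coding map is exact dimensional, with no further assumptions. The supremum of the dimensions of these images is the \emph{dynamical dimension} $\dd\Phi$. We have
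\begin{equation}\label{chain}
\dd\Phi\leq\hd F\leq\lb F\leq\ub F=\pd F.
\end{equation}
The equality holds because every non-empty relatively open subset of $F$ contains an affine copy of $F$.

\section{Results}

Our main result reverses \eqref{chain} up to a factor depending only on the ambient space.

\begin{thm}\label{main}
For every $d\geq1$ there is a constant $C_d$ such that every finite family $\Phi$ of invertible affine contractions of $\R^d$, with self-affine set $F$, satisfies
\[
\pd F\ \leq\ C_d\dd\Phi\ \leq\ C_d\hd F.
\]
\end{thm}

Thus each of the three failures of equality described above is limited to a bounded factor. For the problem in \cite{Box} we obtain the following restriction.

\begin{cor}\label{triples}
Every triple $(s,t,t')=(\hd F,\lb F,\ub F)$ attained by a self-affine set in $\R^d$ satisfies
\[
s\leq t\leq t'\leq\min\{d,C_ds\}.
\]
In particular, there is no $d$ for which the attainable triples are dense in $\{0\leq s\leq t\leq t'\leq d\}$.
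\end{cor}

\begin{proof}
Combine Theorem \ref{main} with \eqref{chain}.
\end{proof}

The linear parts are \emph{completely reducible} if $\R^d$ is a direct sum of invariant subspaces on each of which they act irreducibly. This includes all diagonal systems and all irreducible systems. For this class we can identify the best constant.

\begin{thm}\label{sharp}
If the linear parts of $\Phi$ are completely reducible, then
\[
\pd F\leq d\,\hd F.
\]
For $d\geq2$, the closure of the set of pairs $(\hd F,\pd F)$ attained by such systems is
\[
\Delta_d=\big\{(s,t): 0\leq s\leq t\leq d\min\{s,1\}\big\}.
\]
\end{thm}

These results do not solve the problem in \cite{Box} completely, since we do not determine which lower box dimensions can accompany a given pair. We also do not find the best constant in Theorem \ref{main}. Our proof gives $\log C_d=O(d^2)$, and Theorem \ref{sharp} shows that $C_d\geq d$ is necessary. We do not know whether $\pd F\leq d\,\hd F$ holds for all self-affine sets.

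\subsection{Sponges}\label{sponges}

We first show that diagonal systems approximate every pair in $\Delta_d$. Take integers $2\leq n_1<\dots<n_d$ and a non-empty digit set $\mathcal I\subset\prod_i\{0,\dots,n_i-1\}$. Let $F$ be the associated Bedford--McMullen sponge. Let $\mathcal I_i$ be the projection of $\mathcal I$ to the first $i$ coordinates, with $|\mathcal I_0|=1$. Kenyon and Peres \cite{KP} proved that
\[
\pd F=\sum_{i=1}^d\frac{\log(|\mathcal I_i|/|\mathcal I_{i-1}|)}{\log n_i},
\qquad
\hd F=\max_{\eta}\sum_{i=1}^d\frac{H(\eta_i\mid\eta_1,\dots,\eta_{i-1})}{\log n_i},
\]
where $\eta$ ranges over random elements of $\mathcal I$.

Given $(s,t)\in\Delta_d$, put $\sigma=t/d$ and $\tau=(s-\sigma)/(d-1)$, so that $0\leq\tau\leq\sigma\leq1$. Let $n_i=2^{n^i}$. Let $\mathcal I^{(j)}$ consist of the digit vectors with $\eta_j<\lceil n_j^\sigma\rceil$ and $\eta_i<\lceil n_i^\tau\rceil$ for $i\neq j$, and put $\mathcal I=\bigcup_j\mathcal I^{(j)}$.

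As $n\to\infty$, each term in the first formula tends to $\sigma$, so $\pd F\to t$. For the second formula, let $J$ be the least $j$ with $\eta\in\mathcal I^{(j)}$. The $i$th numerator is at most $H(\eta_i\mid J)+\log d$, so the sum is at most $\sigma+(d-1)\tau+o(1)=s+o(1)$. The uniform distribution on $\mathcal I^{(1)}$ gives a sum of at least $s$. Hence $\hd F\to s$.

\subsection{A degenerate example}

Invertibility cannot be removed from Theorem \ref{main}. Consider
\[
f_1(x,y)=(x/2,\,y/8),\qquad f_2(x,y)=(x/2,\,x/4+y/8),\qquad f_3(x,y)=(1,0).
\]
The attractor consists of the origin and the points $f_w(1,0)$, where $w$ is a word in $\{1,2\}$. It is countable, so its Hausdorff dimension is $0$. The $2^n$ points with $|w|=n$ are $8^{-n}$-separated, so its lower box dimension is at least $1/3$.

Now replace $f_3$ by any invertible affine contraction fixing $(1,0)$. The new attractor contains all these points. By Theorem \ref{main} its Hausdorff dimension is at least $1/(3C_2)$, however strongly the new map contracts.

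\section{Proofs}

Until Section \ref{irreducible} we prove Theorem \ref{main}. The affine hull of $F$ is invariant and our constant will be increasing in $d$, so we may assume that $F$ affinely spans $\R^d$. Fix $0<a\leq b$ such that all singular values of the $A_i$ lie in $[e^{-b},e^{-a}]$.

\subsection{Connecting words}

We will insert short words between long ones to prevent exceptional alignments. This is a familiar device in the theory of matrix products, see \cite{AMS, Feng09}. We need a version which also applies to reducible systems.

Regard affine maps as elements of $\mathrm{GL}_{d+1}(\R)$, and let $G$ be the Zariski closure of the set of all $f_w$. It is a group. Its Zariski identity component $G^\circ$ is an irreducible algebraic set and a normal subgroup of some finite index $q$, see \cite[Chapter 6]{BQ}. Put
\[
\cS=\{w: f_w\in G^\circ\}.
\]
The maps $f_w$ with $w\in\cS$ are Zariski dense in $G^\circ$, and $w^q\in\cS$ for every word $w$. There is therefore a finite set $V$ of words, containing the empty word, such that each word $w$ has an extension $wv\in\cS$ with $v\in V$. In particular, for each $x\in F$ the set $\{f_w(x):w\in\cS\}$ is dense in $F$.

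Let $\cA$ be the algebra spanned by the operators which $G^\circ$ induces on $\bigoplus_j\wedge^j\R^{d+1}$. Give it the operator norm, and put
\[
D=\dim\cA\leq4^{d+1}.
\]
By a \emph{module} we mean an $\cA$-module which is a subquotient of this space, with its induced Euclidean norm. The module $\R^d=\R^d\times\{0\}$ carries the action by linear parts.

Fix a non-zero quotient module $Q$ of $\R^d$, and let $F_Q$ be the image of $F$ in $Q$. Each element of $G^\circ$ induces an invertible affine map of $Q$. For $w\in\cS$ we denote this map by $f_w^Q$, or by $f_w$ when the space is clear. It maps $F_Q$ into itself. Since $F_Q$ affinely spans $Q$, the formula $\|h\|=\sup_{x\in F_Q}|h(x)|$ defines a norm on affine maps $h\colon Q\to Q$. On any non-zero subquotient of $\wedge^jQ$, $j\geq1$, the singular values of $A_w$ lie in
\begin{equation}\label{singular}
\big[e^{-db|w|},\,e^{-a|w|}\big].
\end{equation}
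The \emph{socle} of $Q$ is the sum of its simple submodules. Write it as a direct sum $\bigoplus_iS_i$ of at most $d$ simple modules. For $B=A_w$ with $w\in\cS$, define
\[
\rho(B)=\min_i\|B|_{S_i}\|.
\]

\begin{lma}\label{connect}
For every integer $M\geq D$ there are a set $U\subset\cS$ of $M$ words and a constant $c>0$ such that every $D$-element subset $U'\subset U$ has the following properties.
\begin{enumerate}
\item[(i)] For $E$ in any prescribed finite list of simple modules, and linear maps $L,L'$ of $E$,
\[
\max_{u\in U'}\|L\,(A_u|_E)\,L'\|\geq c\|L\|\|L'\|.
\]
\item[(ii)] For $B=A_w$ with $w\in\cS$, and $y\in Q$,
\[
\max_{u\in U'}|BA_uy|\geq c\rho(B)^d|y|.
\]
\item[(iii)] For every affine map $h\colon Q\to Q$ and every $x\in F_Q$,
\[
\max_{u\in U'}|h(f_u(x))|\geq c\|h\|.
\]
\end{enumerate}
\end{lma}

\begin{proof}
By irreducibility and Zariski density, the image of $\cS$ in $\cA$ is not contained in a finite union of proper subspaces. We can therefore choose $M$ words, one at a time, so that any $D$ of them give a basis of $\cA$. Then every seminorm $\psi$ on $\cA$ satisfies
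\[
\max_{u\in U'}\psi(f_u)\geq c\sup_{\|\xi\|\leq1}\psi(\xi),
\]
with $c$ independent of $\psi$ and $U'$. It suffices to prove each estimate with a supremum over the unit ball of $\cA$. Constants may change from line to line.

If $E$ is simple, then $\cA y=E$ for every non-zero $y\in E$. By compactness,
\begin{equation}\label{simple}
\sup_{\|\xi\|\leq1}|L\xi y|\geq c\|L\||y|.
\end{equation}
Taking $y=L'z$, where $z$ is a unit vector realising $\|L'\|$, proves (i).

For (ii), put $\psi(y)=\sup_{\|\xi\|\leq1}|B\xi y|$ and $\rho=\rho(B)\leq1$. If $z$ lies in the socle, then \eqref{simple}, applied to its largest component in $\bigoplus_iS_i$, gives $\psi(z)\geq c\rho|z|$. Let $\mathcal J$ be the Jacobson radical of $\cA$. The socle is $\{z:\mathcal Jz=0\}$, and $\mathcal J^dQ=0$. Define
\[
m_j=\max\big\{|\xi_1\cdots\xi_jy|:\ \xi_1,\dots,\xi_j\in\mathcal J\text{ of norm at most }1\big\},
\]
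so that $m_0=|y|$ and $m_d=0$. Let $z=\xi_1\cdots\xi_jy$ realise $m_j$. The socle is the common kernel of a basis of $\mathcal J$, so $z$ is within $Cm_{j+1}$ of the socle. Hence
\[
\psi(y)\geq\psi(z)\geq c\rho m_j-Cm_{j+1}.
\]
Thus $m_j\leq C\rho^{-1}(\psi(y)+m_{j+1})$, and iteration gives $|y|\leq C\rho^{-d}\psi(y)$.

For (iii), lift $x$ to a point of $F$. In homogeneous coordinates, $f_u\mapsto|h(f_u(x))|$ extends to a seminorm on $\cA$. Its supremum over $u\in\cS$ is $\|h\|$, by density of the orbit, and the image of $\cS$ in $\cA$ is bounded.
\end{proof}

\subsection{Proof strategy and notation}

We use the following constants, which depend only on $d$:
\[
k=2^{d+1},\qquad K=dk+1,\qquad \ell=k+K,\qquad R=10(d+2),\qquad C_*=64\,\ell R^d\,16^{d+1}.
\]
Note that $kR/2\geq5\ell$. Write $\beta(Q)=\ub F_Q$. We will show that
\begin{equation}\label{induction}
\beta(Q)\leq C_*\dd\Phi+(dK+1)\max_i\beta(Q/S_i).
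\end{equation}
Since $\beta(0)=0$, induction on $\dim Q$ then gives Theorem \ref{main} with $C_d=C_*(dK+2)^d$.

To cover $F_Q$ at scale $e^{-T}$, we stop each coding when one of the $S_i$ has contracted to that scale. The rest of the coding then matters only in $Q/S_i$. We sort the stopped words by their action on $Q/S_i$, at the finer scale $e^{-KT}$. The main step shows that if one class contains many separated maps, then random concatenations from that class produce a measure of large dimension.

From now on, $c$ denotes a positive constant which may change from line to line. It, and the implied constants in $O(\cdot)$, may depend on $\Phi$, $Q$ and the connecting words. They do not depend on $T$, on the class of stopped words, or on the number of words concatenated.

\subsection{Covering estimates}

Let $x\in F$ have coding $i_1i_2\cdots$. Choose $v_n\in V$ such that $w(n)=i_1\cdots i_nv_n\in\cS$, with $v_0$ empty. Consecutive maps $f_{w(n)}$ differ by right multiplication by
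\[
f_{v_n}^{-1}f_{i_{n+1}}f_{v_{n+1}},
\]
which belongs to a fixed finite subset of $G^\circ$. Hence $\rho(A_{w(n)})$ starts at $1$, tends to $0$, and changes by a bounded factor at each step. There is thus $c_0>0$ such that, for $T>0$, the first $w=w(n)$ with $\rho(A_w)\leq e^{-T}$ lies in one of the sets
\[
\cW_i(T)=\big\{w\in\cS:\ \|A_w|_{S_i}\|\leq e^{-T},\ \ \rho(A_w)\geq c_0e^{-T}\big\}.
\]
Moreover, $x=f_w(x')$ for some $x'\in F'=\bigcup_{v\in V}f_v^{-1}(F)$. By \eqref{singular},
\begin{equation}\label{length}
T/(db)\leq|w|\leq T/a+O(1)\qquad\text{for } w\in\cW_i(T).
\end{equation}

The image of $F'$ in $Q/S_i$ has upper box dimension at most $\beta(Q/S_i)$. Indeed, $f_{v^q}$ maps $f_v^{-1}(F)$ into $F$ and induces an invertible affine map of $Q/S_i$.

Suppose that $w\in\cW_i(T)$, and that we know both $f_w^Q$ and the image of $x'$ in $Q/S_i$ to within $e^{-T}$. Since $F'$ is bounded and $\|A_w|_{S_i}\|\leq e^{-T}$, this determines the image of $x$ in $Q$ to within $O(e^{-T})$. Therefore
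\begin{equation}\label{cover}
N(F_Q,e^{-T})\leq\sum_iN\big(\{f_w^Q:w\in\cW_i(T)\},e^{-T}\big)\,e^{(\beta(Q/S_i)+o(1))T}.
\end{equation}

A map $f_w^{Q/S_i}$ is determined, in a bi-Lipschitz way, by its values at $\dim(Q/S_i)+1\leq d$ affinely independent points of $F_{Q/S_i}$. These values also lie in $F_{Q/S_i}$. We can thus divide $\cW_i(T)$ into at most
\begin{equation}\label{classes}
e^{(dK\beta(Q/S_i)+o(1))T}
\end{equation}
classes, in each of which the induced maps of $Q/S_i$ are within $e^{-KT}$ of one another. By \eqref{cover} and \eqref{classes}, inequality \eqref{induction} follows by applying the next proposition to a maximal separated subset of each class.

\begin{prop}\label{fibre}
Let $T$ be large and let $\cW\subset\cW_i(T)$ be non-empty. Suppose that all distinct $w,w'\in\cW$ satisfy
\[
\|f_w^Q-f_{w'}^Q\|\geq e^{-T}\qquad\text{and}\qquad\|f_w^{Q/S_i}-f_{w'}^{Q/S_i}\|\leq e^{-KT}.
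\]
Then $\log|\cW|\leq C_*T\dd\Phi+O(\log T)$.
\end{prop}

\subsection{Proof of the main theorem}

It remains to prove Proposition \ref{fibre}. We begin with a form of Cramer's rule. It allows us to recover $By$ approximately from $LBy$, even if $L$ has extremely small singular values. We use the convention $\|\wedge^0L\|=1$.

\begin{lma}\label{cramer}
Let $L$ and $B$ be linear maps of $Q$ of norm at most $1$. For $0\leq p\leq\dim Q$ and $y\in Q$,
\[
\|\wedge^p(LB)\|\,|By|\ \leq\ \|\wedge^pL\|\,\|\wedge^{p+1}B\|\,|y|+p\,|LBy|.
\]
\end{lma}

\begin{proof}
The case $p=0$ is immediate. Otherwise, choose orthonormal systems $e_1,\dots,e_p$ and $e_1',\dots,e_p'$ such that $\det(\langle LBe_i,e_j'\rangle)=\|\wedge^p(LB)\|$. Put
\[
\zeta=L^*e_1'\wedge\dots\wedge L^*e_p',\qquad
\omega(z_1,\dots,z_p)=\langle z_1\wedge\dots\wedge z_p,\zeta\rangle,
\]
so that $|\zeta|\leq\|\wedge^pL\|$. With $y_i=Be_i$, let
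\[
z=\omega(y_1,\dots,y_p)\,By-\sum_{i=1}^p\omega(y_1,\dots,y_{i-1},By,y_{i+1},\dots,y_p)\,y_i.
\]
Expanding a determinant along its last column gives
\[
\langle z,v\rangle=\langle y_1\wedge\dots\wedge y_p\wedge By,\ \zeta\wedge v\rangle\qquad(v\in Q).
\]
Hence $|z|\leq\|\wedge^pL\|\|\wedge^{p+1}B\||y|$. By Hadamard's inequality, each of the $p$ terms in the sum has norm at most $|LBy|$. Since $\omega(y_1,\dots,y_p)=\|\wedge^p(LB)\|$, the lemma follows.
\end{proof}

\subsubsection{The random construction}

Let $\cW$ be as in Proposition \ref{fibre}, and put $S=S_i$ and $m=\dim Q$. Fix a composition series of each module $\wedge^jQ$, $1\leq j\leq m$. There are at most $2^d$ composition factors in total. For each factor $E$, the integer $\lfloor-\log\|A_w|_E\|\rfloor$ takes $O(T)$ values on $\cW$, by \eqref{singular} and \eqref{length}. At a cost of $O(\log T)$ in $\log|\cW|$, we pass to a subset on which each of these integers has a constant value $a_E$.

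Let $\gamma_j$ be the least $a_E$ among the factors of $\wedge^jQ$, and set $\gamma_0=0$ and $\gamma_{m+1}=\infty$. Let $p\in\{0,\dots,m\}$ be the least index such that $\gamma_{p+1}>R^{p+1}T$. Writing $\Theta=R^pT$, we have
\begin{equation}\label{gap}
\gamma_p\leq\Theta,\qquad\gamma_{p+1}>R\Theta,\qquad T\leq\Theta\leq R^dT.
\end{equation}

Apply Lemma \ref{connect} to the list consisting of these composition factors and the simple summands of the socle, with a fixed
\[
M\geq\max\{8kdD,\ 2Ddb/a\}.
\]
Let $(u_n,w_n)$, $n\geq1$, be independent and uniformly distributed on $U\times\cW$. We call these pairs \emph{blocks}. On $Q$, put
\[
g_n=f_{u_n}\circ f_{w_n},\qquad X_n=\lim_{j\to\infty}g_{n+1}\circ\dots\circ g_j(0)\in F_Q,\qquad X=X_0,
\]
and let $L_n$ be the linear part of $g_1\circ\dots\circ g_n$. Then $X_n$ has the law of $X$ and is independent of the first $n$ blocks.

The same construction in $\R^d$ gives a self-affine measure $\mu$ on $F$, which is exact dimensional by \cite{Feng}. Concatenating the words $u_nw_n$ and forming the tower with height $|u_1w_1|$ gives an ergodic shift invariant measure on the original alphabet. Its image on $F$ is a finite convex combination of invertible affine images of $\mu$. Thus $\dim\mu\leq\dd\Phi$. Since the law of $X$ is a linear image of $\mu$, \eqref{young} gives
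\begin{equation}\label{upper}
\limsup_{\delta\to0}\frac{H(X;\delta)}{\log(1/\delta)}\leq\dd\Phi.
\end{equation}

\subsubsection{Estimates for the linear parts}

We need three estimates. The first is that, for large $T$ and all $n$,
\begin{equation}\label{mean}
\E\big(-\log\|\wedge^pL_n\|\big)\leq2n\Theta.
\end{equation}
This is trivial if $p=0$. Otherwise, choose a factor $E$ of $\wedge^pQ$ with $a_E=\gamma_p$, and condition on $L_n$ and $w_{n+1}$. By Lemma \ref{connect}(i), for all but at most $D-1$ choices of $u_{n+1}$,
\[
\log\|L_n|_E\|-\log\|L_{n+1}|_E\|\leq\gamma_p+O(1).
\]
For the remaining choices, \eqref{singular} and \eqref{length} bound this difference by $dbT/a+O(1)$. By the choice of $M$, its expectation is at most $\gamma_p+T/2+O(1)\leq2\Theta$. Summing, and using $\|\wedge^pL_n\|\geq\|L_n|_E\|$, proves \eqref{mean}.

Second, the linear part $B$ of any $k$ consecutive blocks satisfies
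\begin{equation}\label{rank}
\|\wedge^{p+1}B\|=O(e^{-5\ell\Theta}).
\end{equation}
If $p=m$, the left side is zero. Otherwise, use an orthonormal basis adapted to the composition series of $\wedge^{p+1}Q$. Each of the $k$ matrices is then block triangular with norm at most $1$, and its diagonal blocks have norm at most $e^{-\gamma_{p+1}}$. In the expansion of their product, each non-zero term contains fewer than $2^d=k/2$ off-diagonal blocks. The norm is therefore $O(e^{-k\gamma_{p+1}/2})$. Now use \eqref{gap} and $kR/2\geq5\ell$.

Third, for a suitable constant $c_1>0$, the same product satisfies
\begin{equation}\label{socle}
\rho(B)\geq c_1e^{-kT}
\end{equation}
with probability at least $1-kdD/M\geq7/8$. To see this, apply Lemma \ref{connect}(i) at each of the $k$ steps on each simple summand of the socle, recalling that $\rho(A_w)\geq c_0e^{-T}$ on $\cW$.

\subsubsection{Information in \texorpdfstring{$K$}{K} blocks}

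The next lemma uses the two hypotheses on $\cW$ in turn. Separation gives $X$ large entropy at scale $e^{-KT}$. Closeness in the quotient forces almost all of this entropy to come from the first $K$ blocks.

\begin{lma}\label{information}
Let $B=A_w$, with $w\in\cS$, be a fixed matrix satisfying \eqref{socle}. Let $Y$ be the grid cube of side $e^{-KT}$ containing $BX$. Then
\[
H(Y)\geq D^{-2}\log|\cW|-O(1)
\]
and
\[
H\big(Y\mid(u_1,w_1),\dots,(u_K,w_K)\big)=O(1).
\]
\end{lma}

\begin{proof}
Fix $x\in F_Q$ and a $D$-element set $U'\subset U$. Apply Lemma \ref{connect}(iii) to differences of the maps in $\cW$. It shows that the $e^{-T}$-cubes containing the points $f_{w_1}(f_u(x))$, $u\in U'$, determine $w_1$ up to $O(1)$ choices. Hence
\[
\sum_{u\in U'}H\big(f_{w_1}(f_u(x));e^{-T}\big)\geq\log|\cW|-O(1).
\]
Average over all choices of $U'$. Put $X'=f_{w_1}(X_1)=f_{w_1}f_{u_2}(f_{w_2}(X_2))$. Since $w_1$, $u_2$ and $f_{w_2}(X_2)$ are independent, and conditioning reduces entropy, we obtain
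\[
H(X';e^{-T})\geq D^{-1}\log|\cW|-O(1).
\]
By Lemma \ref{connect}(ii) and \eqref{socle}, we have $\max_{u\in U'}|BA_uy|\geq ce^{-dkT}|y|$. Since $K=dk+1$, the $e^{-KT}$-cubes containing $Bf_u(X')$, $u\in U'$, determine the $e^{-T}$-cube containing $X'$ up to $O(1)$ choices. Therefore
\[
\sum_{u\in U'}H\big(Bf_u(X');e^{-KT}\big)\geq H(X';e^{-T})-O(1).
\]
Average over $U'$ again. As $X=f_{u_1}(X')$ with $u_1$ independent of $X'$, the first assertion follows.

For the second, note from \eqref{singular} and \eqref{length} that each block contracts by a factor at most $e^{-aT/(db)}$. Thus the next $J=\lceil Kdb/a\rceil$ blocks determine $X_K$ to within $O(e^{-KT})$. Replacing their words $w_n$ by one fixed member of $\cW$ changes the image of $X_K$ in $Q/S$ by $O(e^{-KT})$. Only the connecting words then remain to be chosen. So there is a fixed set $P\subset F_Q$, with $|P|\leq M^J$, such that
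\[
X_K=z+y+O(e^{-KT})\qquad\text{for some } z\in P\text{ and } y\in S\text{ with } |y|=O(1).
\]
Also $\|L_K|_S\|\leq e^{-KT}$. Given the first $K$ blocks, $X$ consequently lies in one of $M^J$ balls of radius $O(e^{-KT})$. The same holds for $BX$, because $\|B\|\leq1$.
\end{proof}

\subsubsection{The lower bound for the dimension}

Fix $n\geq1$, and put
\[
\delta=\exp(-KT-16n\ell\Theta).
\]
Let $Z$ be the grid cube of side $\delta$ containing $X$. Divide the first $n\ell$ blocks into $n$ consecutive groups of $\ell=k+K$ blocks, indexed by $j=0,\dots,n-1$. Let $B_j$ be the linear part of the first $k$ blocks of group $j$, so that $L_{j\ell+k}=L_{j\ell}B_j$. Let $\Gamma_j$ be the list of its last $K$ blocks, and let $\Pi_j$ be the list of all blocks preceding $\Gamma_j$.

Call $j$ \emph{good} if $B_j$ satisfies \eqref{socle} and
\begin{align}
\|\wedge^pL_{j\ell+k}\|&\geq e^{-4\ell\Theta}\,\|\wedge^pL_{j\ell}\|,\label{good1}\\
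\|\wedge^pL_{j\ell+k}\|&\geq e^{-16n\ell\Theta}.\label{good2}
\end{align}
This event is determined by $\Pi_j$.

The sequence $-\log\|\wedge^pL_i\|$ is non-negative and non-decreasing. By \eqref{mean}, its value at $i=n\ell$ has expectation at most $2n\ell\Theta$. Hence the expected number of indices failing \eqref{good1} is at most $n/2$. By Markov's inequality, each index fails \eqref{good2} with probability at most $1/8$. Each also fails \eqref{socle} with probability at most $1/8$. The expected number of good indices is therefore at least $n/4$.

Condition on a value of $\Pi_j$ for which $j$ is good. Then
\[
X=\text{constant}+L_{j\ell}B_jX_{j\ell+k},
\]
and the blocks coding $X_{j\ell+k}$ retain their original distribution. Let $Y_j$ be the $e^{-KT}$-cube containing $B_jX_{j\ell+k}$.

Suppose that two possible values of $X_{j\ell+k}$, with difference $y$, give the same value of $Z$. Then $|y|=O(1)$ and $|L_{j\ell}B_jy|=O(\delta)$. Lemma \ref{cramer}, together with \eqref{rank}, \eqref{good1} and \eqref{good2}, gives
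\[
|B_jy|=O\big(e^{4\ell\Theta}e^{-5\ell\Theta}+e^{16n\ell\Theta}\delta\big)=O(e^{-KT}),
\]
where we used $\ell\Theta\geq KT$. Thus $H(Y_j\mid Z)=O(1)$ under this conditioning.

Write $I$ for mutual information. Under the same conditioning, Lemma \ref{information} yields
\[
I(Z;\Gamma_j)\geq H(Y_j)-H(Y_j\mid\Gamma_j)-H(Y_j\mid Z)\geq D^{-2}\log|\cW|-C,
\]
where $C=O(1)$. We may assume that the last expression is positive, since otherwise the proposition holds already. Removing the conditioning and using the chain rule, we obtain
\[
H(X;\delta)=H(Z)\geq\sum_{j=0}^{n-1}I(Z;\Gamma_j\mid\Pi_j)\geq\frac n4\big(D^{-2}\log|\cW|-C\big).
\]
Divide by $\log(1/\delta)$ and let $n\to\infty$, keeping $T$ and $\cW$ fixed. By \eqref{upper},
\[
\log|\cW|\leq64\,\ell D^2\Theta\dd\Phi+O(1)\leq C_*T\dd\Phi+O(1).
\]
Restoring the loss of $O(\log T)$ from the passage to a subset proves Proposition \ref{fibre}. This gives \eqref{induction} and completes the proof of Theorem \ref{main}. \qed

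\subsection{The completely reducible case}\label{irreducible}

In this case Falconer's method \cite{Fal89} can be applied directly to projections onto lines. For a detailed study of such projections, see \cite{BKK}. We no longer assume that $F$ spans $\R^d$.

Write $\R^d=\bigoplus_jV_j$, where the linear parts act irreducibly on each $V_j$. Let $F_j$ be the component of $F$ in $V_j$. After passing to an iterate of $\Phi$ if necessary, this is a self-affine set in $V_j$. We have
\[
\ub F\leq\sum_j\ub F_j\qquad\text{and}\qquad\hd F_j\leq\hd F.
\]
It therefore suffices to prove the inequality in Theorem \ref{sharp} when the linear parts act irreducibly on $\R^d$. Rescale so that $F$ has diameter at most $1$.

For a linear functional $v$ of norm $1$, irreducibility gives words $u_1,\dots,u_d$ such that the functionals $v\circ A_{u_i}$ form a basis of the dual space. By compactness of the unit sphere, these words can be taken from a fixed finite set, with
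\[
\max_i|v(A_{u_i}y)|\geq c|y|
\]
for a uniform $c>0$. Since $f_{u_i}(F)\subset F$, it follows that $N(F,r)\leq C\,N(v(F),r)^d$ uniformly in $v$ and $r$. Thus, for a uniform $c'>0$ and every $0<r<1$, each set $v(F)$ contains
\[
n(r)=\big\lceil c'N(F,r)^{1/d}\big\rceil
\]
points which are $3r$-separated.

For each of these points, choose a coding of a preimage in $F$, and take its shortest prefix $w$ with $\|v\circ A_w\|\leq r$. The resulting sets $v(f_w(F))$ are $r$-separated subsets of $v(F)$. Each is a similar copy of $v'(F)$ for some unit functional $v'$, with ratio in $[e^{-b}r,r]$.

We may repeat the construction inside each copy. At stage $j$ this produces $n(r)^j$ compact sets, separated by at least $(e^{-b}r)^j$. Giving them equal mass and applying the mass distribution principle, we obtain
\[
\hd F\geq\hd v(F)\geq\frac{\log n(r)}{\log(1/r)+b}.
\]
Letting $r\to0$ along a sequence which realises the upper box dimension gives $\hd F\geq\ub F/d$.

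Every attainable pair therefore lies in $\Delta_d$, and Section \ref{sponges} shows that the attainable pairs are dense there. This proves Theorem \ref{sharp}. \qed

\end{document}
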